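\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\dd}{\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

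\begin{document}

\title[Topological Expansion in Complex Multi-Matrix Models]{Topological Expansion in Complex Multi-Matrix Models and Lattice Gauge Theory. Small Coupling Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the topological expansion for the partition function
\[
Z_N(t)=\int_\Ga \exp\Big(N\Tr\sum_p t_p\,m_p\Big)\dd\mu_N
\]
of a model with any number of Hermitian or unitary $N\times N$ matrices, where the $m_p$ are arbitrary noncommutative monomials and the couplings $t_p$ are complex. We show that $Z_N(t)$ has no zeros for $\max|t_p|<\ep$, with $\ep$ independent of $N$. In this region $N^{-2}\log Z_N(t)$ expands in powers of $N^{-2}$, with a remainder after $G$ terms of order $C^G(2G)!N^{-2G}$. For the groups $U(N)$ and $SU(N)$, $\ep$ is also independent of the number of matrices. In particular, the strong coupling series of lattice Yang--Mills theory converge in a disk of 't~Hooft couplings that depends neither on $N$ nor on the volume. The proof rests on a deformation of the cycle of integration, generated by the planar loop equations, which reduces the oscillation of the integrand from order $N^2$ to order one.
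\end{abstract}

\keywords{Multi-matrix model, partition function, topological expansion, complex coupling, Lee--Yang zeros, loop equations, lattice gauge theory, cluster expansion.}
\subjclass[2020]{60B20, 15B52, 81T13, 81T25, 82B20}

\maketitle

\section{Introduction}\label{s:intro}

This paper is concerned with the large $N$ behavior of matrix integrals with several matrices and complex coupling constants,
\begin{equation}\label{ZN}
Z_N(t)=\int_\Ga e^{N\Tr V}\dd\mu_N,\qquad V=\sum_{p\in P}t_p\,m_p,\qquad t\in\C^P.
\end{equation}
Here $\mu_N$ is the Gaussian measure on tuples of Hermitian matrices or the Haar measure on tuples of unitary matrices, and the $m_p$ are monomials in these matrices. Since the works of 't~Hooft \cite{tH}, Br\'ezin, Itzykson, Parisi and Zuber \cite{BIPZ}, and Bessis, Itzykson and Zuber \cite{BIZ}, the free energy has been expected to have the \emph{topological expansion}
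\begin{equation}\label{top}
F_N(t):=\frac1{N^2}\log\frac{Z_N(t)}{Z_N(0)}\sim\sum_{g=0}^\infty\frac{F^{(2g)}(t)}{N^{2g}},
\end{equation}
in which $F^{(2g)}$ counts maps on a surface of genus $g$. The functions $F^{(2g)}$ are analytic at $t=0$, and their singularities in the complex domain govern the counting problem. It is therefore natural to ask whether \eqref{top} holds for complex $t$. The first thing to show is that the zeros of $Z_N(t)$ do not approach the origin as $N\to\infty$. This is where arguments based on positivity fail: for non-real $t$ the phase of the integrand in \eqref{ZN} varies by an amount of order $N^2$.

For one Hermitian matrix, \eqref{ZN} reduces to a log-gas, and much is known. Ercolani and McLaughlin \cite{EMcL} proved \eqref{top} for small real couplings. Bleher, Dea\~no and Yattselev \cite{BDY} proved it for the complex cubic potential in the entire one-cut region of the parameter plane. The two-cut region was studied in \cite{BBDY} and the complex quartic potential in \cite{BGM}, while Guionnet, Kozlowski and Little \cite{GKL} treated all one-cut regular complex polynomial potentials. These works deform the contour for a single eigenvalue into an $S$-curve. With several matrices there is in general no reduction to eigenvalues, and no such curve.

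For several matrices and small couplings for which $\Tr V$ is \emph{real}, expansion \eqref{top} is due to Guionnet and Maurel-Segala \cite{GMS,MS} in the Hermitian case, and to Collins, Guionnet and Maurel-Segala \cite{CGMS} and Guionnet and Novak \cite{GN} in the unitary case. Collins \cite{Col} had earlier proved the convergence of each Taylor coefficient of the unitary free energy. For complex couplings, the results known to us concern special integrals. Novak \cite{Nov} used character expansions to prove an $N$-independent zero-free region and the topological expansion for the Harish-Chandra--Itzykson--Zuber (HCIZ) and Br\'ezin--Gross--Witten (BGW) integrals, as conjectured for the former in \cite{GGN}. The loop vertex expansion gives $N$-independent domains of analyticity for quartic and monomial interactions \cite{Riv,GK,KRS}.

The same question arises in lattice gauge theory, where the number of matrices is also large. With the normalization \eqref{ZN}, the disk in which the cluster expansion of Osterwalder and Seiler \cite{OS} applies shrinks to a point as $N\to\infty$. For small real couplings independent of $N$, the large $N$ limit and the $1/N$ expansion were obtained in \cite{Cha,CJ,Jaf}, the mass gap in \cite{SZZ,Nis}, and the area law in \cite{CNS2}. These results do not show that the finite $N$ theory is analytic in a disk independent of $N$.

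We answer the question for arbitrary monomials $m_p$. There is $\ep>0$, independent of $N$, such that $Z_N(t)\neq0$ and \eqref{top} holds for $\max|t_p|<\ep$, with a remainder bound of optimal factorial order. For unitary matrices the estimates are also uniform in the number of matrices. We are not aware of an earlier proof of these statements. Unlike those of \cite{BDY}, our results are confined to small couplings, and we do not locate the boundary of the zero-free region.

The role of the $S$-curve is played by a cycle $\Phi(\Ga)$ in the complexified space of matrices. The map $\Phi$ is the flow of a holomorphic vector field that solves the \emph{planar} loop equation at every point of a neighborhood of $\Ga$, and not only on average. The non-planar terms of the equation are smaller by a factor $N^{-2}$. As a result, on $\Phi(\Ga)$ the integrand equals the reference measure times a constant times $e^R$, where $R$ is small uniformly in $N$.

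Several ingredients have precedents. Real changes of variables that remove an interaction were constructed by L\"uscher \cite{Lus} in gauge theory, by Guionnet and Shlyakhtenko \cite{GS} in free probability, and, in approximate form, by Shcherbina \cite{Shc}, Bekerman, Figalli and Guionnet \cite{BFG}, and Figalli and Guionnet \cite{FG}. Complex maps of this kind were proposed as a remedy for the sign problem by Lawrence and Yamauchi \cite{LY}. Contraction estimates for loop equations with Catalan-type weights are used in \cite{GMS,Cha}, and a truncation of the loop equations at finite $N$ in \cite{CNS1}.

The material is arranged as follows:
\begin{itemize}
\item In Section~\ref{s:models} we define the models.
\item In Section~\ref{s:main} we state the main results.
\item In Section~\ref{s:loop} we write the loop equations as pointwise identities and estimate their terms.
\item In Section~\ref{s:def} we construct the map $\Phi$.
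\item In Section~\ref{s:aa} we use $\Phi$ to prove that $Z_N(t)$ does not vanish.
\item In Section~\ref{s:ae} we derive the topological expansion and its consequences for lattice gauge theory.
\end{itemize}

\section{Matrix Models and Strings}\label{s:models}

Let $I$ be a finite set of indices. We write $\tr=N^{-1}\Tr$. The operator norm of a matrix is $\|\cdot\|$, and the Hilbert--Schmidt norm of a tuple of matrices is $\|\cdot\|_2$.

\begin{definition}
In the \emph{Hermitian model} the random letters are Hermitian matrices $X_i$, $i\in I$. The probability measure $\mu_N$ has density proportional to $\exp(-\frac N2\sum_i\Tr X_i^2)$, and $\Ga=\{X:\|X_i\|\le L,\ i\in I\}$ for a fixed $L\in[4,\infty]$.

In the \emph{unitary model} the random letters are $U_i$ and $U_i^{-1}$, $i\in I$, and $\mu_N$ is the Haar probability measure on $\Ga=U(N)^I$ or $\Ga=SU(N)^I$. Any finite family of deterministic $N\times N$ matrices of norm at most $1$ may be used as additional letters.
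\end{definition}

A \emph{word} $w$ is a formal product of letters. Its length $|w|$ is the number of random letters in it, counted without cancellations. We assume that the monomials in \eqref{ZN} are words with $1\le|m_p|\le D$, and that each index $i$ occurs in at most $\Delta$ of them. We put $|t|=\max_p|t_p|$.

The cutoff $L<\infty$ is the usual way to define the Hermitian integral for potentials that are not confining, such as cubic ones \cite{GMS}. Without it, a condition on $t$ is needed for convergence.

\begin{definition}
In the unitary model, and in the Hermitian model with $L<\infty$, every $t$ is \emph{admissible}. If $L=\infty$, we let $D$ be even, fix $\delta>0$, and call $t$ admissible if
\begin{equation}\label{stab}
\re\Tr V_D(X)\le-\delta|t|\sum_i\Tr X_i^D
\end{equation}
for all Hermitian tuples $X$, where $V_D$ is the sum of the terms of $V$ of length $D$.
\end{definition}

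If $t$ is admissible, then so is $\tau t$ for $\tau\in[0,1]$. By the H\"older and Young inequalities, $\re\Tr V\le C|t|N$ on $\Ga$ in the Hermitian model.

A \emph{string} is a finite list $s=(w_1,\dots,w_k)$ of words of positive length. We put
\[
|s|=\sum_j|w_j|,\qquad W_s=\prod_j\tr w_j,\qquad \la W_s\ra=\frac1{Z_N(t)}\int_\Ga W_s\,e^{N\Tr V}\dd\mu_N,
\]
the last expression being defined when $Z_N(t)\ne0$. The empty string $\varnothing$ has $W_\varnothing=1$. We extend $s\mapsto W_s$ to linear combinations of strings by linearity.

Throughout the paper, \emph{constants in the unitary model depend only on $D$ and $\Delta$}. In the Hermitian model they may depend on $I$, on the words $m_p$, and on $L$ or $\delta$. They never depend on $N$.

\section{Main Results}\label{s:main}

\subsection{Zeros of $Z_N(t)$}

\begin{theorem}\label{Zeros}
There are $\ep>0$ and $C<\infty$ such that, for all $N\ge1$ and all admissible $t$ with $|t|<\ep$,
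\[
Z_N(t)\neq0\qquad\text{and}\qquad |\la W_s\ra|\le C^{|s|}.
\]
The estimate holds for every string in the unitary model, and for $|s|\le N+D$ in the Hermitian model.
\end{theorem}

We prove Theorem~\ref{Zeros} in Section~\ref{s:aa}. It allows us to define $F_N(t)$ by \eqref{top}, with the logarithm continued along the segment $[0,t]$.

\subsection{Asymptotic expansion of $F_N(t)$}

\begin{theorem}\label{FreeEnergy}
There are $\ep>0$, $C<\infty$, and functions $F^{(2g)}$ and $W_s^{(2g)}$ holomorphic in the polydisk $|t|<\ep$, with the following property. For all $N\ge1$, $G\ge0$, admissible $t$ in this polydisk, and strings $s$ as in Theorem~\ref{Zeros},
\begin{align}
\Big|F_N(t)-\sum_{g<G}\frac{F^{(2g)}(t)}{N^{2g}}\Big|&\le|P|\,\frac{C^{G+1}(2G)!}{N^{2G}},\label{oc1}\\
\Big|\la W_s\ra-\sum_{g<G}\frac{W_s^{(2g)}(t)}{N^{2g}}\Big|&\le\frac{C^{|s|+G+1}(2G)!}{N^{2G}}.\label{oc2}
\end{align}
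Moreover, $|F^{(2g)}|\le|P|C^{g+1}(2g)!$ and $|W_s^{(2g)}|\le C^{|s|+g+1}(2g)!$ in the polydisk.

The coefficients depend on $N$ only through the normalized traces of words in the deterministic letters, and they converge whenever all these traces converge. In the Hermitian model they do not depend on $L$, and
\begin{equation}\label{maps}
F^{(2g)}(t)=\sum_{k\ne0}\mathsf M_g(k)\prod_{p\in P}\frac{t_p^{k_p}}{k_p!}.
\end{equation}
Here $\mathsf M_g(k)$ is the number of ways to glue $k_p$ labeled stars of type $m_p$, $p\in P$, into a connected map of genus $g$, pairing only half-edges with the same index.
\end{theorem}

We prove Theorem~\ref{FreeEnergy} in Section~\ref{s:ae}. For $V=uX^3$, the coefficients \eqref{maps} are the generating functions of $3$-valent graphs considered in \cite{BDY}. The choices $V=tAUBU^{-1}$ and $V=t(AU+BU^{-1})$ give the HCIZ and BGW integrals of \cite{Nov}. The growth $(2g)!$ agrees with the bound proved in \cite{BEG} for coefficients produced by topological recursion.

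\begin{remark}
Taking $G$ proportional to $N$ in \eqref{oc1} determines $F_N(t)$ up to an error $\mathcal O(|P|e^{-cN})$. This is optimal. Indeed, let $V=t(U+U^{-1})$ on $U(N)$. The Haar average of $|\Tr U|^{2k}$ is $k!$ for $k\le N$, and $(N+1)!-1$ for $k=N+1$, see \cite{Rains}. Therefore
\[
F_N(t)=t^2-\frac{N^{2N}}{((N+1)!)^2}\,t^{2N+2}+\cdots.
\]
Thus $F^{(0)}=t^2$ and $F^{(2g)}=0$ for $g\ge1$, while $\sup_{|t|<\ep}|F_N-t^2|\ge\ep^{2N+2}/(N+1)^2$ by Cauchy's estimate. In particular, $(2G)!$ in \eqref{oc1} cannot be replaced by $((2G)!)^\theta$ with $\theta<1$.
\end{remark}

\subsection{Lattice gauge theory}

Let $I$ be the set of edges of a cube in $\Z^d$, $d\ge2$, and let $U_p$ be the product of the matrices $U_i^{\pm1}$ around an oriented plaquette $p$. Lattice Yang--Mills theory with group $U(N)$ or $SU(N)$ in the 't~Hooft scaling is the unitary model with
\[
V=\beta\sum_pU_p,
\]
where both orientations of each plaquette are included. Here $D=4$ and $\Delta=4(d-1)$, whatever the size of the cube.

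\begin{corollary}\label{Lattice}
There are $\beta_0>0$ and $C<\infty$, depending only on $d$, such that the following holds for all $N\ge2$ and all complex $|\beta|<\beta_0$.
\begin{itemize}
\item[(a)] The partition function does not vanish, for any cube.
\item[(b)] As the cubes increase to $\Z^d$, the free energy per site and the expectations $\la W_s\ra$ converge to functions holomorphic in $|\beta|<\beta_0$. Hence their Taylor series, the strong coupling series, converge in this disk. The limits satisfy \eqref{oc1}, with $|P|$ replaced by $d(d-1)$, and \eqref{oc2}.
\item[(c)] If $w$ is the product of the matrices around an $a\times b$ rectangle, then $|\la\tr w\ra|\le C^{a+b}(|\beta|/\beta_0)^{ab}$.
\end{itemize}
\end{corollary}

Corollary~\ref{Lattice} is proved in Section~\ref{s:ae}. Part (c) extends to complex $\beta$ the area law in the 't~Hooft regime, proved for real $\beta$ in \cite{CNS2}.

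\section{Loop Equations}\label{s:loop}

Let $\Ga^\C$ be the $I$-th power of $\mathrm{Mat}_N(\C)$, $GL_N(\C)$ or $SL_N(\C)$, according to the model. The measure $\mu_N$ is the restriction of a holomorphic form $\Omega$ of top degree on $\Ga^\C$. For a holomorphic vector field $\xi$, define $\dv\xi$ by $\mathcal L_\xi\Omega=(\dv\xi)\Omega$, where $\mathcal L$ is the Lie derivative. Put $\cV=N\Tr V$. Set $\eta=1$ for $SU(N)$ and $\eta=0$ otherwise.

\subsection{Vector fields attached to strings}

Let $s=(w_1,\dots,w_k)$ be non-empty. Rotate $w_1$ cyclically so that $w_1=Mu$, where $M$ is its first random letter, and put $W'=\prod_{j\ge2}\tr w_j$. The field $\xi_s$ moves only the matrix $M$ (and with it $M^{-1}$), with velocity
\[
\dot M=\begin{cases}-W'u&\text{(Hermitian)},\\ W'(w_1-\eta\tr w_1)M&\text{(unitary)}.\end{cases}
\]
For a word $w$, let $n(w)$ be the number of letters $M$ minus the number of letters $M^{-1}$ in $w$, and let $n(s)=\sum_jn(w_j)$. Define a signed sum of words by
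\[
w_1\circ w=\begin{cases}-\sum_{w=vMv'}vuv'&\text{(Hermitian)},\\[2pt] \sum_{w=vMv'}vw_1Mv'-\sum_{w=vM^{-1}v'}vM^{-1}w_1v'&\text{(unitary)}.\end{cases}
\]
Each word in $w_1\circ w$ has length at most $|w_1|+|w|$. Put also
\[
\Sigma=\begin{cases}\sum_{u=vMv'}\tr v\tr v'&\text{(Hermitian)},\\[2pt] \sum_{u=vM^{-1}v'}\tr v\tr v'-\sum_{u=vMv'}\tr(Mv)\tr(Mv')&\text{(unitary)}.\end{cases}
\]
We define linear combinations of strings $\cS s$ (splittings), $\cD_ts$ (deformations) and $\cM s$ (mergers) by reading off the terms of
\begin{align*}
W_{\cS s}&=W'\Sigma,\\
W_{\cD_ts}&=-W'\sum_pt_p\big(\tr(w_1\circ m_p)-\eta\,n(m_p)\tr w_1\tr m_p\big),\\
W_{\cM s}&=-\sum_{j\ge2}\tr(w_1\circ w_j)\prod_{l\ne1,j}\tr w_l+\eta\,n(s)W_s.
\end{align*}
The words in each term are listed in the order written. The normalized trace of a word of length zero is a number of modulus at most $1$, and we absorb it into the coefficient. We set $\cT_t=\cS+\cD_t$.

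\begin{lemma}\label{l:loop}
For every non-empty string $s$, it holds on $\Ga^\C$ that
\begin{equation}\label{loop}
\dv\xi_s+\xi_s\cV=N^2\big(W_s-W_{\cT_ts}\big)-W_{\cM s}.
\end{equation}
\end{lemma}

\begin{proof}
The Leibniz rule gives $\xi_s(\tr w)=W'\big(\tr(w_1\circ w)-\eta\,n(w)\tr w_1\tr w\big)$. Hence $\xi_s\cV=-N^2W_{\cD_ts}$. It remains to show that
\begin{equation}\label{div}
\dv\xi_s=N^2(W_s-W'\Sigma)-W_{\cM s}.
\end{equation}
Let $E_{ab}$ be the matrix units, so that $\sum_{a,b}(vE_{ab}v')_{ab}=\Tr v\Tr v'$.

In the Hermitian model, $\dv\xi_s=\sum_{a,b}\partial\dot M_{ab}/\partial M_{ab}-N\Tr(M\dot M)$. The last term equals $N^2W_s$. In the sum, differentiating $u$ gives $-N^2W'\Sigma$, and differentiating $W'$ gives $-W_{\cM s}$.

In the unitary model, let $\partial_{ab}$ be the field $\dot M=E_{ab}M$, and let $\partial=\sum_a\partial_{aa}$. The fields $\partial_{ab}-\eta\delta_{ab}\partial/N$ are tangent to the group and preserve $\Omega$, and
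\[
\xi_s=\sum_{a,b}W'(w_1)_{ab}\big(\partial_{ab}-\eta\delta_{ab}\partial/N\big).
\]
Thus $\dv\xi_s=\sum_{a,b}\partial_{ab}\big(W'(w_1)_{ab}\big)-\eta\,\partial W_s$, and $\partial W_s=n(s)W_s$. Differentiating the first letter of $w_1$ gives $N^2W_s$. Differentiating its other letters gives $-N^2W'\Sigma$, where we use $\tr(MvM^{-1})=\tr v$. Differentiating $W'$ gives the remaining part of $-W_{\cM s}$. This proves \eqref{div}.
\end{proof}

\subsection{Weights}

Given $Q\ge10$ and $\La\in\{1,2,\dots\}\cup\{\infty\}$, put $K=200Q$ and
\[
\om(0)=1,\qquad \om(\ell)=K^\ell\kappa(\ell),\quad \kappa(\ell)=\frac1{200}\Big(\frac1{\ell^2}+\frac1\La\Big),\quad \ell\ge1.
\]
Define $\om(s)=\prod_j\om(|w_j|)$. For a linear combination of strings $h=\sum_sh(s)s$, put $\|h\|_\om=\sum_s|h(s)|\om(s)$. Since $\om(\ell)\ge Q\om(\ell-1)$, we have
\begin{equation}\label{ombounds}
Q^{|s|}\le\om(s)\le K^{|s|}.
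\end{equation}

\begin{lemma}\label{l:weights}
If $0<|s|\le\La$, then
\[
\|\cS s\|_\om\le\tfrac3{20}\,\om(s),\qquad \|\cD_ts\|_\om\le2D\Delta K^D|t|\,\om(s),\qquad \|\cM s\|_\om\le201\La^2\om(s).
\]
In particular, if $20D\Delta K^D|t|\le1$, then $\|\cT_ts\|_\om\le\om(s)/4$. If, in addition, $x\in\C$ and $|x|\le(30\La)^{-2}$, then
\begin{equation}\label{contr}
\|\cT_ts+x\cM s\|_\om\le\om(s)/2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=|w_1|$. A splitting replaces $w_1$ by two words of lengths $a$ and $b$, where either $a+b=\ell$ and $a,b\ge1$, or $a+b=\ell-2$ and $a,b\ge0$. Each pair $(a,b)$ occurs at most once. We have $\kappa(b)\le4\kappa(\ell)$ for $b\ge\ell/2$, and $\sum_{a\le\La}\kappa(a)\le3/200$. Hence
\[
\sum_{a+b=\ell,\ a,b\ge1}\om(a)\om(b)\le2\cdot4\cdot\tfrac3{200}\,\om(\ell)=\tfrac{12}{100}\,\om(\ell).
\]
By the same estimate, the pairs with $a+b=\ell-2$ contribute at most $3\om(\ell-2)\le\frac3{100}\om(\ell)$. This proves the first bound.

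At most $\Delta$ monomials contribute to $\cD_ts$. The coefficients coming from one of them have total modulus at most $2D|t|$. Each resulting string has weight at most $K^D\om(s)$, because $\om$ is increasing, $\om(\ell+D)\le K^D\om(\ell)$, and $\om(|m_p|)\le K^D$.

There are at most $|s|$ merged strings in $\cM s$. Each has weight at most $200\La\,\om(s)$, because $\om(\ell+\ell')\le\om(\ell)\om(\ell')/\kappa(\ell')$. The term containing $\eta$ adds at most $|s|\om(s)$.
\end{proof}

\section{Deformation of $\Ga$}\label{s:def}

Let $O\subset\Ga^\C$ be the open set on which every random letter has norm less than $5$. Let $O_0\subset\Ga^\C$ consist of the tuples whose components lie at operator distance less than $1/4$ from Hermitian matrices of norm at most $4$ (Hermitian model), or from unitary matrices (unitary model).

For $\sigma\subset P$, let $I(\sigma)$ be the set of indices occurring in the words $m_p$, $p\in\sigma$. Let $t^\sigma$ be obtained from $t$ by setting $t_p=0$ for $p\notin\sigma$. We call $p,p'\in P$ \emph{adjacent} if $m_p$ and $m_{p'}$ have an index in common. Each $p$ is adjacent to at most $D\Delta$ elements of $P$, including itself.

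\begin{proposition}\label{p:flow}
There are $\ep_0>0$ and $C<\infty$ with the following property. For all $N$ and $|t|<\ep_0$ there exist a number $c(t)$, a holomorphic function $R(t)$ on $O_0$, and a continuously differentiable family of holomorphic maps $\Phi_\tau:O_0\to O$, $\tau\in[0,1]$, with $\Phi_0=\mathrm{id}$, such that $\Phi=\Phi(t):=\Phi_1$ satisfies
\begin{equation}\label{pull}
\Phi^*\big(e^{\cV}\Omega\big)=e^{N^2c(t)+R(t)}\,\Omega.
\end{equation}
Moreover:
\begin{itemize}
\item[(a)] $\Phi$ moves each matrix by at most $C|t|\le1/4$ in the operator norm. In the Hermitian model, its differential satisfies $\|\Phi'-\mathrm{id}\|_{2\to2}\le C|t|$ on $O_0$.
\item[(b)] $\Phi(t)$ and $R(t)$ are holomorphic in $t$, and $\sup_{O_0}|R(t^\sigma)|\le C|\sigma||t|$ for all $\sigma\subset P$.
\item[(c)] $\Phi(t^\sigma)$ and $R(t^\sigma)$ involve only the matrices with indices in $I(\sigma)$. If $I(\sigma)$ and $I(\sigma')$ are disjoint, then
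\[
\Phi(t^{\sigma\cup\sigma'})=\Phi(t^\sigma)\circ\Phi(t^{\sigma'}),\qquad R(t^{\sigma\cup\sigma'})=R(t^\sigma)+R(t^{\sigma'}).
\]
\end{itemize}
\end{proposition}

\begin{proof}
We use the weight $\om$ with $Q=10$ and $\La=\infty$. On $O$ we have $|W_s|\le5^{|s|}$ and $|W_{\cM s}|\le2|s|5^{|s|}$, and the velocity of the matrix $X_i$ or $U_i$ moved by $\xi_s$ has norm at most $10\cdot5^{|s|}$. In the Hermitian model we also have $\|\xi_s'\|_{2\to2}\le|s|5^{|s|}$. To see this for the terms in which a trace is differentiated in a direction $H$, use $\|u\|_2|\tr(Hv)|\le\|u\|\|v\|\|H\|_2$.

By \eqref{ombounds}, each of these four quantities is at most $10\,\om(s)$. Let $h$ be a combination of non-empty strings with $\|h\|_\om<\infty$. Then the series
\[
W_h,\qquad \xi_h:=\sum_sh(s)\xi_s,\qquad W_{\cM h}:=\sum_sh(s)W_{\cM s}
\]
converge uniformly on $O$. By Lemma~\ref{l:weights} and the Weierstrass theorem, \eqref{loop} holds on $O$ with $s$ replaced by $h$.

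\emph{The vector field.} Let $\Pi$ be the projection that deletes the empty string. Regard $V$ as a combination of one-word strings, so that $\cV=N^2W_V$. For small $\ep_0$ and $\tau\in[0,1]$, Lemma~\ref{l:weights} allows us to define
\begin{equation}\label{htau}
h_\tau=\sum_{n\ge0}(\Pi\cT_{\tau t})^nV,\qquad \|h_\tau\|_\om\le2K^D\sum_p|t_p|.
\end{equation}
Then $h_\tau-\cT_{\tau t}h_\tau=V-c_\tau\varnothing$, where $c_\tau$ is the coefficient of $\varnothing$ in $\cT_{\tau t}h_\tau$. Put $\xi_\tau=\xi_{h_\tau}$ and $r_\tau=W_{\cM h_\tau}$. Identity \eqref{loop}, for the couplings $\tau t$, becomes
\begin{equation}\label{homol}
\dv\xi_\tau+\tau\xi_\tau\cV=\cV-N^2c_\tau-r_\tau,\qquad \sup_O|r_\tau|\le C\sum_p|t_p|.
\end{equation}
No factor of $N$ appears in the bound for $r_\tau$, and this is the essential point.

Next we bound the velocity of a single matrix, uniformly in $I$. With $\mathcal B=(1-\Pi\cS)^{-1}$, which has norm at most $2$, we can rewrite \eqref{htau} as
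\[
h_\tau=\sum_pt_p\sum_{j\ge0}(\mathcal B\,\Pi\cD_{\tau t})^j\mathcal B\,m_p.
\]
A splitting introduces no new index. A deformation introduces only the indices of a monomial that shares an index with the string. Therefore the term $(p,j)$ can move the $i$-th matrix only if $p$ is at most $j$ adjacency steps from a monomial containing $i$. There are at most $\Delta(D\Delta)^j$ such $p$. So, for small $\ep_0$, the velocity of the $i$-th matrix under $\xi_\tau$ has norm at most
\begin{equation}\label{vel}
20K^D|t|\sum_{j\ge0}\Delta(D\Delta)^j\big(4D\Delta K^D|t|\big)^j\le C|t|\le1/4.
\end{equation}

\emph{The flow.} Let $\Phi_\tau$ be the flow of the time-dependent field $-\xi_\tau$. By \eqref{vel}, a trajectory that starts in $O_0$ stays in a compact subset of $O$ for $\tau\le1$. By \eqref{homol},
\[
\frac{\dd}{\dd\tau}\Phi_\tau^*\big(e^{\tau\cV}\Omega\big)=\Phi_\tau^*\Big(\big(\cV-\tau\xi_\tau\cV-\dv\xi_\tau\big)e^{\tau\cV}\Omega\Big)=\big(N^2c_\tau+r_\tau\circ\Phi_\tau\big)\Phi_\tau^*\big(e^{\tau\cV}\Omega\big).
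\]
This gives \eqref{pull} with $c=\int_0^1c_\tau\dd\tau$ and $R=\int_0^1r_\tau\circ\Phi_\tau\,\dd\tau$.

Claim (a) follows from \eqref{vel}, the bound on $\xi_s'$, and Gronwall's inequality. Claim (b) follows from \eqref{homol} and the holomorphic dependence of solutions of differential equations on parameters.

For the couplings $t^\sigma$, all strings in $h_\tau$ have their indices in $I(\sigma)$. If $I(\sigma')$ is disjoint from $I(\sigma)$, the monomials in $\sigma'$ do not deform these strings. Hence $h_\tau$, $\xi_\tau$ and $r_\tau$ for $\sigma\cup\sigma'$ are the sums of those for $\sigma$ and for $\sigma'$, and the two summands involve disjoint sets of matrices. This proves (c).
\end{proof}

\section{Asymptotic Analysis}\label{s:aa}

In this section we prove Theorem~\ref{Zeros}. We also show that, for some constant $Q_0$,
\begin{equation}\label{approxloop}
\big|\big\la W_s-W_{\cT_ts}-N^{-2}W_{\cM s}\big\ra\big|\le Q_0^{|s|}e^{-N/64},\qquad 0<|s|\le N.
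\end{equation}

\subsection{Unitary model}

Holomorphic forms of top degree are closed, and $\Phi_\tau$ is a homotopy of the compact cycle $\Ga$. So \eqref{pull} gives
\begin{equation}\label{unit1}
\int_\Ga W_s\,e^{\cV}\dd\mu_N=e^{N^2c}\int_\Ga(W_s\circ\Phi)\,e^R\dd\mu_N.
\end{equation}
For a fixed set $P$ this already proves Theorem~\ref{Zeros}, because $|e^R-1|\le1/2$ for small $t$. To obtain an $\ep$ independent of $P$, we use the following standard form of the high temperature cluster expansion (compare \cite{KP}). We include the short proof.

\begin{lemma}\label{l:cluster}
Let $\{R_\sigma\}$ be a finite family of bounded measurable functions on a product of probability spaces indexed by $I$. Suppose that $R_\sigma$ depends only on the coordinates in a non-empty set $I(\sigma)$, and that the numbers $a_\sigma=2^{|I(\sigma)|}\sup|e^{R_\sigma}-1|$ satisfy
\[
\sum_{\sigma:\,i\in I(\sigma)}a_\sigma\le1/4,\qquad i\in I.
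\]
Let $R=\sum_\sigma R_\sigma$. Then $\int e^R\ne0$, and every bounded $H$ that depends only on the coordinates in $B\subset I$ satisfies
\[
\Big|\int He^R\Big|\le2^{|B|}\sup|H|\,\Big|\int e^R\Big|.
\]
\end{lemma}

\begin{proof}
For $J\subset I$, put $R^J=\sum_{I(\sigma)\subset J}R_\sigma$ and $z_J=\int e^{R^J}$. We prove the claims for $R^J$ and $B\subset J$ by induction on $|J|$. The case $J=\varnothing$ is trivial.

Let $B\subset J$ be non-empty. Then
\[
e^{R^J}=e^{R^{J\setminus B}}\sum_{\mathcal F}\prod_{\sigma\in\mathcal F}\big(e^{R_\sigma}-1\big),
\]
where $\mathcal F$ runs over all families of those $\sigma$ for which $I(\sigma)$ lies in $J$ and meets $B$. Multiply by $H$, integrate first over the coordinates in $B$, and apply the induction hypothesis for $J\setminus B$. The term $\mathcal F$ is then bounded by $\sup|H|\,|z_{J\setminus B}|\prod_{\sigma\in\mathcal F}a_\sigma$. Summing over $\mathcal F$, we get
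\begin{equation}\label{cl1}
\Big|\int He^{R^J}\Big|\le e^{|B|/4}\sup|H|\,|z_{J\setminus B}|.
\end{equation}
For $H=1$ and $B=\{i\}$, the empty family contributes exactly $z_{J\setminus\{i\}}$. Hence $|z_J|\ge(2-e^{1/4})|z_{J\setminus\{i\}}|>0$. The same inequality holds for all subsets of $J$, so $|z_{J\setminus B}|\le(2-e^{1/4})^{-|B|}|z_J|$. Since $e^{1/4}/(2-e^{1/4})<2$, the claim follows from \eqref{cl1}.
\end{proof}

Fix a string $s$ and put $H(t)=W_s\circ\Phi(t)$, so that $|H|\le5^{|s|}$ on $\Ga$. For $\sigma\subset P$, define
\[
R_\sigma=\sum_{\sigma'\subset\sigma}(-1)^{|\sigma\setminus\sigma'|}R(t^{\sigma'}),\qquad H_\sigma=\sum_{\sigma'\subset\sigma}(-1)^{|\sigma\setminus\sigma'|}H(t^{\sigma'}).
\]
By M\"obius inversion, $R=\sum_\sigma R_\sigma$ and $H=\sum_\sigma H_\sigma$. Proposition~\ref{p:flow}(b,c) has the following consequences.
\begin{itemize}
\item $R_\sigma$ depends only on the matrices with indices in $I(\sigma)$. It vanishes unless $\sigma$ is non-empty and connected under adjacency.
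\item $H_\sigma$ depends only on the matrices with indices in $I(\sigma)$ or in $s$. It vanishes unless every connected component of $\sigma$ shares an index with $s$.
\item Both functions are holomorphic in $|t|<\ep_0$, and vanish if $t_p=0$ for some $p\in\sigma$. They therefore vanish to order $|\sigma|$ at $t=0$. By the Schwarz lemma,
\[
\sup_\Ga|R_\sigma|\le C|\sigma|\,(2|t|/\ep_0)^{|\sigma|},\qquad \sup_\Ga|H_\sigma|\le5^{|s|}(2|t|/\ep_0)^{|\sigma|}.
\]
\end{itemize}

A connected set of $n$ elements of $P$ can be traced, starting from any of its elements, by a walk of $2(n-1)$ steps. So there are at most $(D\Delta)^{2n}$ connected sets $\sigma$ with $|\sigma|=n$ and $i\in I(\sigma)$. Also, $|I(\sigma)|\le D|\sigma|$. Consequently, there is $\ep>0$, depending only on $D$ and $\Delta$, such that for $|t|<\ep$ the functions $R_\sigma$ satisfy the hypothesis of Lemma~\ref{l:cluster}, and
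\[
\sum_{\sigma\text{ connected},\ i\in I(\sigma)}y^{|\sigma|}\le1,\qquad y:=2^{D+1}|t|/\ep_0.
\]
Lemma~\ref{l:cluster} and \eqref{unit1} now give $Z_N(t)\ne0$ and
\[
|\la W_s\ra|\le\sum_\sigma2^{|s|+D|\sigma|}\sup_\Ga|H_\sigma|\le10^{|s|}\sum_{\sigma:\,H_\sigma\ne0}y^{|\sigma|}\le20^{|s|}.
\]
In the last step we assigned to each component of $\sigma$ an index that it shares with $s$. Distinct components receive distinct indices, and $s$ has at most $|s|$ indices.

This proves Theorem~\ref{Zeros} in the unitary model. The left-hand side of \eqref{approxloop} is zero here, by \eqref{loop} and the Stokes theorem.

\subsection{Hermitian model: the contour}

The map $\Phi$ is defined only on matrices of bounded norm, and it does not preserve the boundary of $\Ga$. We therefore switch it off on the eigenspaces of large eigenvalues.

Fix smooth functions $\chi:\mathbb R\to[0,1]$ and $\rho:\mathbb R\to[-4,4]$ with bounded derivatives, such that $\chi=1$ and $\rho(x)=x$ on $[-3,3]$, and $\chi=0$ outside $(-4,4)$. For a Hermitian tuple $X$, put
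\[
\widetilde X_i=\rho(X_i),\qquad \widetilde Y=\Phi(\widetilde X),\qquad T=\widetilde Y-\widetilde X,\qquad Y_i=X_i+\chi(X_i)T_i\chi(X_i),
\]
and define a smooth map $\Psi$ by $\Psi(X)=Y$. Let $\nu=\nu(X)$ be the total number of eigenvalues of the matrices $X_i$ outside $[-3,3]$. If $\nu(X)=0$, then $\Psi$ and $\Phi$ agree at $X$ together with their differentials.

\begin{lemma}\label{l:stokes}
If $4\le L<\infty$ and $\alpha$ is an entire form of top degree, then $\int_\Ga\alpha=\int_\Ga\Psi^*\alpha$.
\end{lemma}

\begin{proof}
Apply the Stokes theorem to the homotopy $Y^\tau=X+\tau(Y-X)$ on the convex body $\Ga\times[0,1]$. It suffices to show that the pullback of $\alpha$ vanishes on $\partial\Ga\times[0,1]$.

At almost every point of $\partial\Ga$, exactly one eigenvalue $\lambda$, of one matrix $X_i$, has modulus $L$. Its unit eigenvector $v$ can be chosen to depend smoothly on $X$ nearby. Since $\chi(X_i)v=0$, we have $Y_i^\tau v=\lambda v$ and $v^*Y_i^\tau=\lambda v^*$. Differentiate the first identity along $\partial\Ga\times[0,1]$, where $\lambda$ is locally constant, and multiply by $v^*$. We get $v^*(\dd Y_i^\tau)v=0$. The image of the differential thus lies in a complex hyperplane, on which $\alpha$ vanishes.
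\end{proof}

Define a function $J$ on Hermitian tuples by $\Psi^*(e^{\cV}\Omega)=e^{N^2c}J\,\Omega$.

\begin{lemma}\label{l:J}
If $t$ is admissible and $|t|$ is small, then $J=e^R$ where $\nu=0$, and
\[
|J|\le\exp\big(C|t|(1+N\nu)\big)\quad\text{on }\Ga.
\]
\end{lemma}

\begin{proof}
The first claim is \eqref{pull}. For the second, we divide the definition of $J$ at $X$ by identity \eqref{pull} at $\widetilde X$. This gives
\[
J=e^{R(\widetilde X)}\,\frac{\det\Psi'(X)}{\det\Phi'(\widetilde X)}\,\exp\Big(\cV(Y)-\cV(\widetilde Y)-\frac N2\sum_i\Tr\big(Y_i^2-X_i^2-\widetilde Y_i^2+\widetilde X_i^2\big)\Big),
\]
where $\Psi'(X)$ is extended to all matrices by complex linearity. Recall that $|R|\le C|t|$ and $\|T_i\|\le C|t|$. We estimate the remaining factors one at a time.

\emph{Jacobian.} In an eigenbasis of $X_i$, the differentials of $\chi(X_i)$ and $\rho(X_i)$ multiply matrix entries by divided differences of $\chi$ and $\rho$. They are thus bounded in the norm $\|\cdot\|_{2\to2}$. By Proposition~\ref{p:flow}(a), both $\Psi'(X)$ and $\Phi'(\widetilde X)$ are within $C|t|$ of the identity.

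Let $\pi_i$ be the spectral projection of $X_i$ for $[-3,3]$. The subspace of tuples with $H_i=\pi_iH_i\pi_i$ has codimension at most $2N\nu$. On this subspace the differential of $\chi(X_i)$ is zero and that of $\rho(X_i)$ is the identity. So the compressions of $\Psi'(X)$ and $\Phi'(\widetilde X)$ to it coincide, and the difference of these operators has rank at most $4N\nu$. The ratio of the determinants therefore has modulus at most $(1+C|t|)^{4N\nu}$.

\emph{Gaussian term.} The $i$-th trace equals
\[
2\Tr\big((\chi(X_i)^2X_i-\rho(X_i))T_i\big)+\Tr\big((\chi(X_i)T_i\chi(X_i))^2-T_i^2\big).
\]
The function $\chi(x)^2x-\rho(x)$ is bounded and vanishes on $[-3,3]$, and $\chi(X_i)-1$ has rank at most $\nu$. Hence both terms are $\mathcal O(|t|\nu)$.

\emph{Interaction.} Write $Y_i=\widetilde Y_i+\Theta_i+\Xi_i$, where
\[
\Theta_i=X_i-\widetilde X_i,\qquad \Xi_i=\chi(X_i)T_i\chi(X_i)-T_i.
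\]
Here $\Theta_i$ is Hermitian of rank at most $\nu$, the matrix $\Xi_i$ has rank at most $2\nu$, and $\widetilde Y_i$ and $\Xi_i$ are bounded. Put $\theta=(\sum_i\Tr|\Theta_i|^D)^{1/D}$ and expand $\Tr m_p(Y)-\Tr m_p(\widetilde Y)$. Every term is the trace of a product of rank at most $2\nu$. By H\"older's inequality for Schatten norms, a term with $j$ factors $\Theta_i$ has modulus at most $C\nu^{1-j/D}\theta^j$.

If $L<\infty$, then $\theta^D\le C\nu$. If $L=\infty$, the terms with $j=D$, multiplied by their couplings, add up to $\Tr V_D(\Theta)$. By \eqref{stab}, its real part is at most $-\delta|t|\theta^D$. By Young's inequality, the terms with $j<D$ contribute at most $\delta|t|\theta^D+C|t|\nu$. In both cases, $\re(\cV(Y)-\cV(\widetilde Y))\le C|t|N\nu$.
\end{proof}

\subsection{Hermitian model: the estimates}

Let $f(X)$ be the Hilbert--Schmidt distance from $X$ to the set $\{\|X_i\|\le5/2,\ i\in I\}$. The measure of this set tends to $1$ as $N\to\infty$, see \cite{AGZ}, so it is at least $1/2$ for $N\ge N_0$. The Gaussian isoperimetric inequality \cite{Led} then gives $\mu_N(f\ge r)\le e^{-Nr^2/2}$ for $r>0$. Integrating by parts, we get
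\begin{equation}\label{tail}
\int_{f\ge1/4}e^{Nf^2/4}\dd\mu_N\le2e^{-N/64}.
\end{equation}

We have $\|X_i\|\le5/2+f$, and $\nu\le4f^2$ by the Hoffman--Wielandt inequality. So, for small $\ep$, Lemma~\ref{l:J} gives $|J|\le2e^{Nf^2/8}$ on $\Ga$. For $|s|\le N+D$ we also have
\[
|W_s\circ\Psi|\le(3+f)^{|s|}\le C^{|s|}e^{Nf^2/8}.
\]
Together with \eqref{tail}, these bounds yield
\begin{equation}\label{outliers}
\int_{\Ga\cap\{f\ge1/4\}}|J|\,|W_s\circ\Psi|\,\dd\mu_N\le4C^{|s|}e^{-N/64},\qquad |s|\le N+D.
\end{equation}

By Lemma~\ref{l:stokes},
\begin{equation}\label{herm1}
\int_\Ga W_s\,e^{\cV}\dd\mu_N=e^{N^2c}\int_\Ga(W_s\circ\Psi)J\,\dd\mu_N.
\end{equation}
When $L=\infty$, we apply the lemma with a finite cutoff and let it tend to infinity, using the absolute convergence of both integrals.

The set $\{f<1/4\}$ lies in $\Ga$. On it $\nu=0$, $J=1+\mathcal O(|t|)$, and $|W_s\circ\Psi|\le5^{|s|}$. Thus \eqref{outliers} and \eqref{herm1} give
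\begin{equation}\label{herm2}
\big|e^{-N^2c}Z_N(t)-1\big|\le C|t|+Ce^{-N/64}\le1/2,
\end{equation}
after $\ep$ is decreased and $N_0$ increased. They also give $|\la W_s\ra|\le C^{|s|}$ for $|s|\le N+D$.

To prove \eqref{approxloop}, let $\alpha=\iota_{\xi_s}(e^{\cV}\Omega)$ be the interior product. By \eqref{loop}, the left-hand side of \eqref{approxloop} is the modulus of $N^{-2}Z_N^{-1}\int_\Ga\dd\alpha$. Let $\psi=\min\{1,\max\{0,2-4f\}\}$. This Lipschitz function is supported in $\{\nu=0\}$, a compact subset of the interior of $\Ga$. By \eqref{herm1} and integration by parts,
\[
\int_\Ga\dd\alpha=\int_\Ga(1-\psi)\Psi^*\dd\alpha-\int_\Ga\dd\psi\wedge\Phi^*\alpha.
\]
Both integrands vanish where $f<1/4$. By \eqref{loop} and \eqref{outliers}, the first integral is at most $C^{|s|}N^2e^{-N/64}|e^{N^2c}|$ in modulus. By \eqref{pull}, the second integrand equals $(\zeta\psi)e^{N^2c+R}\Omega$, where $\zeta=(\Phi')^{-1}(\xi_s\circ\Phi)$. Since $|\zeta\psi|\le C\|\zeta\|_2\le C\sqrt N\,5^{|s|}$, the second integral obeys the same bound by \eqref{tail}. In view of \eqref{herm2}, this proves \eqref{approxloop} for $N\ge N_0$.

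For each of the finitely many $N<N_0$, dominated convergence shows that $Z_N(t)\to Z_N(0)>0$ as $t\to0$ through admissible values. Only finitely many strings have to be considered for these $N$. So all the claims hold after another change of the constants. This finishes the proof of Theorem~\ref{Zeros}.

\section{Asymptotic Expansions}\label{s:ae}

We compare $\la W_s\ra$ with the solutions of truncated loop equations, in which $N^{-2}$ is replaced by a complex variable $x$. Increase $Q_0$ so that $Q_0\ge2000$ and so that it serves as the constant in both Theorem~\ref{Zeros} and \eqref{approxloop}. Decrease $\ep$ so that $\ep\le1$ and the condition on $t$ in Lemma~\ref{l:weights} holds for $Q=2Q_0$, and hence also for $Q=10$. Put $K_1=400Q_0$.

\subsection{Truncated loop equations}

For $1\le\La<\infty$, $|x|\le(30\La)^{-2}$ and $|t|<\ep$, consider the system
\begin{equation}\label{trunc}
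\varphi_\La(s)=\begin{cases}1,&s=\varnothing,\\ \varphi_\La(\cT_ts+x\cM s),&0<|s|\le\La,\\ 0,&|s|>\La,\end{cases}
\end{equation}
where functions on strings are extended by linearity. By \eqref{contr} with $Q=10$, the right-hand side defines a contraction of the set $\{\varphi:\varphi(\varnothing)=1,\ |\varphi|\le\om\}$. So \eqref{trunc} has a solution with $|\varphi_\La(s)|\le2000^{|s|}\le Q_0^{|s|}$. This solution is a uniform limit of polynomials in $x$, $t$, and the normalized traces of deterministic words. We let $\varphi_0$ be the indicator function of $\varnothing$.

From now on, $\om$ is the weight with $Q=2Q_0$.

\begin{lemma}\label{l:max}
Let $1\le\La<\infty$ and $|x|\le(30\La)^{-2}$. Let $u$ be a bounded function on strings of length at most $\La+D$, with $u(\varnothing)=0$. Suppose that $|u(s)|\le a\,\om(s)$ for $|s|>\La$, and that
\[
|u(s)-u(\cT_ts+x\cM s)|\le a\,\om(s),\qquad 0<|s|\le\La.
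\]
Then $|u|\le2a\,\om$.
\end{lemma}

\begin{proof}
Let $b=\sup_{|s|\le\La}|u(s)|/\om(s)$. Then $b\le a+\frac12\max\{a,b\}$ by \eqref{contr}, so $b\le2a$.
\end{proof}

Put $u_\La=\varphi_\La-\varphi_{\La-1}$. For $|s|\ge\La$ we have $|u_\La(s)|\le Q_0^{|s|}\le2^{-\La}(2Q_0)^{|s|}$. For shorter strings, $u_\La$ solves the homogeneous equation. Lemma~\ref{l:max} at level $\La-1$, which is not needed when $\La=1$, therefore gives for all $s$
\begin{equation}\label{ae1}
|u_\La(s;x)|\le2^{1-\La}K_1^{|s|},\qquad |x|\le(30\La)^{-2}.
\end{equation}
Next, let $\La_0=\lfloor N/60\rfloor$. We argue in the same way with the difference $\la W_s\ra-\varphi_{\La_0}(s;N^{-2})$, using Theorem~\ref{Zeros} and \eqref{approxloop}, and taking $a=2^{-\La_0}+e^{-N/64}$. This gives
\begin{equation}\label{ae2}
\big|\la W_s\ra-\varphi_{\La_0}(s;N^{-2})\big|\le CK_1^{|s|}e^{-N/100}
\end{equation}
for all strings covered by Theorem~\ref{Zeros}.

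\subsection{Correlation functions}

Let $s\ne\varnothing$, and write $u_\La(s;x)=\sum_gu_{\La,g}(s)x^g$. By \eqref{ae1} and Cauchy's estimate,
\[
|u_{\La,g}(s)|\le2^{1-\La}K_1^{|s|}(30\La)^{2g}.
\]
Since $\La^n\le2^nn!\,e^{\La/2}$ and $e^{1/2}<2$, we have
\begin{equation}\label{ae3}
\sum_{\La\ge1}2^{-\La}\La^n\le C\,2^nn!.
\end{equation}
We can thus define
\[
W_s^{(2g)}(t):=\sum_{\La\ge1}u_{\La,g}(s).
\]
The series converges uniformly in $t$ and in the deterministic traces. So $W_s^{(2g)}$ is holomorphic in $|t|<\ep$, is bounded by $C^{|s|+g+1}(2g)!$, and has the stated dependence on these traces. It does not involve $L$.

The expression under the modulus in \eqref{oc2} equals
\begin{multline*}
\big(\la W_s\ra-\varphi_{\La_0}(s;N^{-2})\big)+\sum_{\La\le\La_0}\sum_{g\ge G}\frac{u_{\La,g}(s)}{N^{2g}}-\sum_{\La>\La_0}\sum_{g<G}\frac{u_{\La,g}(s)}{N^{2g}}.
\end{multline*}
The first term is bounded by means of \eqref{ae2} and the inequality $e^{-N/100}\le(2G)!(100/N)^{2G}$. In both double sums,
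\[
(30\La/N)^{2g}=4^{-g}(60\La/N)^{2g}\le4^{-g}(60\La/N)^{2G}.
\]
Indeed, $60\La/N\le1$ and $g\ge G$ in the first sum, while $60\La/N>1$ and $g<G$ in the second. By \eqref{ae3}, the two sums are at most $CK_1^{|s|}(120/N)^{2G}(2G)!$ in total. This proves \eqref{oc2}.

\subsection{Free energy}

Differentiating $\log Z_N(\tau t)$ with respect to $\tau$, we get
\begin{equation}\label{ae4}
F_N(t)=\sum_pt_p\int_0^1\la\tr m_p\ra\big|_{\tau t}\,\dd\tau.
\end{equation}
Define $F^{(2g)}$ by the same formula, with $\la\tr m_p\ra$ replaced by $W^{(2g)}_{m_p}$. Then \eqref{oc1} and the stated properties of $F^{(2g)}$ follow from those of the correlation functions.

It remains to prove \eqref{maps}, and for this we may take $L=4$. Then \eqref{oc1} holds in a full polydisk. By Cauchy's estimate, the Taylor coefficients of $F^{(2g)}$ are the coefficients of $N^{-2g}$ in the expansions of the Taylor coefficients of $F_N$.

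The derivative of $N^2F_N$ of order $k$ at $t=0$ is a joint cumulant of the variables $N\Tr m_p$ under $\mu_N$ conditioned on $\Ga$. By \eqref{tail}, it differs from the unconditioned cumulant by an exponentially small amount. By Wick's formula, the unconditioned cumulant equals $\sum_g\mathsf M_g(k)N^{2-2g}$, see \cite{BIZ,GMS}. This finishes the proof of Theorem~\ref{FreeEnergy}.

\subsection{Lattice gauge theory}

We prove Corollary~\ref{Lattice} with $\beta_0=\ep$. Part (a) is contained in Theorem~\ref{Zeros}.

The coefficient of $\beta^n$ in $\la W_s\ra$ is a sum of joint Haar cumulants of $W_s$ and $n$ plaquette variables. Such a cumulant vanishes if its arguments split into two groups with no common edge. Hence the coefficient is independent of the cube once the distance from $s$ to the boundary exceeds $2n$. By \eqref{oc2} and Cauchy's estimate, the same is true for the Taylor coefficients of $W_s^{(2g)}$.

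All these functions are bounded in $|\beta|<\beta_0$ uniformly in the cube. They therefore converge locally uniformly, at a rate controlled by the distance from $s$ to the boundary, and \eqref{oc2} passes to the limit. The claims for the free energy per site follow from \eqref{ae4}, because the proportion of plaquettes within a fixed distance of the boundary tends to zero. This proves (b).

The Haar measure is invariant under multiplication of any one $U_i$ by an $N$-th root of unity. So the integral of $\tr w\prod_{j=1}^n\tr U_{p_j}$ vanishes unless the loop of $w$ and the boundaries of $p_1,\dots,p_n$ add up to zero modulo $N$. Project this relation onto the plane of the rectangle. A finitely supported $2$-chain in the plane is determined by its boundary, so each of the $ab$ unit squares of the rectangle is the projection of some $p_j$. Thus $\la\tr w\ra$ vanishes to order at least $ab$ at $\beta=0$. Part (c) now follows from Theorem~\ref{Zeros} and the Schwarz lemma.

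\begin{thebibliography}{99}

\bibitem{AGZ} G. W. Anderson, A. Guionnet, and O. Zeitouni. An Introduction to Random Matrices. Cambridge University Press, 2010.

\bibitem{BBDY} A. Barhoumi, P. Bleher, A. Dea\~no, and M. Yattselev. Investigation of the two-cut phase region in the complex cubic ensemble of random matrices. {\it J. Math. Phys.} {\bf 63} (2022), 063303.

\bibitem{BFG} F. Bekerman, A. Figalli, and A. Guionnet. Transport maps for $\beta$-matrix models and universality. {\it Comm. Math. Phys.} {\bf 338} (2015), 589--619.

\bibitem{BIZ} D. Bessis, C. Itzykson, and J.-B. Zuber. Quantum field theory techniques in graphical enumeration. {\it Adv. Appl. Math.} {\bf 1} (1980), 109--157.

\bibitem{BDY} P. Bleher, A. Dea\~no, and M. Yattselev. Topological expansion in the complex cubic log-gas model. One-cut case. {\it J. Stat. Phys.} {\bf 166} (2017), 784--827.

\bibitem{BGM} P. Bleher, R. Gharakhloo, and K. T.-R. McLaughlin. Phase diagram and topological expansion in the complex quartic random matrix model. {\it Comm. Pure Appl. Math.} {\bf 77} (2024).

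\bibitem{BEG} G. Borot, B. Eynard, and A. Giacchetto. The factorial growth of topological recursion. arXiv:2409.17838.

\bibitem{BIPZ} E. Br\'ezin, C. Itzykson, G. Parisi, and J.-B. Zuber. Planar diagrams. {\it Comm. Math. Phys.} {\bf 59} (1978), 35--51.

\bibitem{CNS1} S. Cao, R. Nissim, and S. Sheffield. Expanded regimes of area law for lattice Yang--Mills theories. Preprint, 2025.

\bibitem{CNS2} S. Cao, R. Nissim, and S. Sheffield. Dynamical approach to area law for lattice Yang--Mills. Preprint, 2025.

\bibitem{Cha} S. Chatterjee. Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit. {\it Comm. Math. Phys.} {\bf 366} (2019), 203--268.

\bibitem{CJ} S. Chatterjee and J. Jafarov. The $1/N$ expansion for $SO(N)$ lattice gauge theory at strong coupling. arXiv:1604.04777.

\bibitem{Col} B. Collins. Moments and cumulants of polynomial random variables on unitary groups, the Itzykson--Zuber integral, and free probability. {\it Int. Math. Res. Not.} (2003), no. 17, 953--982.

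\bibitem{CGMS} B. Collins, A. Guionnet, and \'E. Maurel-Segala. Asymptotics of unitary and orthogonal matrix integrals. {\it Adv. Math.} {\bf 222} (2009), 172--215.

\bibitem{EMcL} N. M. Ercolani and K. T.-R. McLaughlin. Asymptotics of the partition function for random matrices via Riemann--Hilbert techniques and applications to graphical enumeration. {\it Int. Math. Res. Not.} (2003), no. 14, 755--820.

\bibitem{FG} A. Figalli and A. Guionnet. Universality in several-matrix models via approximate transport maps. {\it Acta Math.} {\bf 217} (2016), 81--176.

\bibitem{GGN} I. P. Goulden, M. Guay-Paquet, and J. Novak. Monotone Hurwitz numbers and the HCIZ integral. {\it Ann. Math. Blaise Pascal} {\bf 21} (2014), 71--89.

\bibitem{GKL} A. Guionnet, K. Kozlowski, and A. Little. Asymptotic expansion of the partition function for $\beta$-ensembles with complex potentials. arXiv:2411.10610.

\bibitem{GMS} A. Guionnet and \'E. Maurel-Segala. Combinatorial aspects of matrix models. {\it ALEA} {\bf 1} (2006), 241--279.

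\bibitem{GN} A. Guionnet and J. Novak. Asymptotics of unitary multimatrix models: the Schwinger--Dyson lattice and topological recursion. {\it J. Funct. Anal.} {\bf 268} (2015), 2851--2905.

\bibitem{GS} A. Guionnet and D. Shlyakhtenko. Free monotone transport. {\it Invent. Math.} {\bf 197} (2014), 613--661.

\bibitem{GK} R. Gurau and T. Krajewski. Analyticity results for the cumulants in a random matrix model. arXiv:1409.1705.

\bibitem{tH} G. 't Hooft. A planar diagram theory for strong interactions. {\it Nucl. Phys. B} {\bf 72} (1974), 461--473.

\bibitem{Jaf} J. Jafarov. Wilson loop expectations in $SU(N)$ lattice gauge theory. Preprint, 2016.

\bibitem{KP} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. {\it Comm. Math. Phys.} {\bf 103} (1986), 491--498.

\bibitem{KRS} T. Krajewski, V. Rivasseau, and V. Sazonov. Constructive matrix theory for higher-order interaction. {\it Ann. Henri Poincar\'e} {\bf 20} (2019), 3997--4032.

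\bibitem{LY} S. Lawrence and Y. Yamauchi. Normalizing flows and the real-time sign problem. {\it Phys. Rev. D} {\bf 103} (2021), 114509.

\bibitem{Led} M. Ledoux. The Concentration of Measure Phenomenon. American Mathematical Society, 2001.

\bibitem{Lus} M. L\"uscher. Trivializing maps, the Wilson flow and the HMC algorithm. {\it Comm. Math. Phys.} {\bf 293} (2010), 899--919.

\bibitem{MS} \'E. Maurel-Segala. High order expansion of matrix models and enumeration of maps. arXiv:math/0608192.

\bibitem{Nis} R. Nissim. $U(N)$ lattice Yang--Mills in the 't Hooft regime. Preprint, 2025.

\bibitem{Nov} J. Novak. On the complex asymptotics of the HCIZ and BGW integrals. arXiv:2006.04304.

\bibitem{OS} K. Osterwalder and E. Seiler. Gauge field theories on a lattice. {\it Ann. Physics} {\bf 110} (1978), 440--471.

\bibitem{Rains} E. M. Rains. Increasing subsequences and the classical groups. {\it Electron. J. Combin.} {\bf 5} (1998), R12.

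\bibitem{Riv} V. Rivasseau. Constructive matrix theory. {\it J. High Energy Phys.} (2007), no. 9, 008.

\bibitem{Shc} M. Shcherbina. Change of variables as a method to study general $\beta$-models: bulk universality. {\it J. Math. Phys.} {\bf 55} (2014), 043504.

\bibitem{SZZ} H. Shen, R. Zhu, and X. Zhu. A stochastic analysis approach to lattice Yang--Mills at strong coupling. {\it Comm. Math. Phys.} {\bf 400} (2023), 805--851.

\end{thebibliography}
\end{document}
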